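# Local cohomological dimension and tight closure are not computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Walther and Lyubeznik gave algorithms for the cohomological dimension of an ideal in a polynomial ring. Walther left open the case of singular rings. We prove that no algorithm exists in that case, in any characteristic, even for an ideal generated by variables in a cubic hypersurface. The cohomological dimension of a smooth quasi-projective variety is also not computable. In positive characteristic we deduce that tight closure membership is undecidable, and that tight closure differs from plus closure over finite fields.

## 1. Introduction

For an ideal $I$ of a Noetherian ring $R$, let $\operatorname{cd}(R,I)$ be the largest $i$ with $H^i_I(R)\ne0$. For a variety $T$, let $\operatorname{cd}(T)$ be the largest $i$ with $H^i(T,\mathcal F)\neq0$ for some quasi-coherent $\mathcal F$.

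### Previous results

Walther [Wa] showed how to compute $\operatorname{cd}(R,I)$ for regular affine algebras $R$ of characteristic zero. Lyubeznik [Ly] had treated polynomial rings of characteristic $p$. For singular $R$, Walther records that no algorithm is known, "irrespective of the characteristic of the base field" [Wa, §§1.3, 6.4]. The Hartshorne–Lichtenbaum theorem [Ha] settles the vanishing of $H^{\dim R}_I(R)$. Bhatt and Ma [BM] recently found local cohomology modules with nonclosed support, in degrees below the cohomological dimension.

In a domain of characteristic $p$, an element $f$ lies in the *tight closure* $I^*$ if some $c\neq0$ satisfies $cf^q\in I^{[q]}$ for all large powers $q$ of $p$ [HH]. Algorithms for $I^*$ are known in special cases, notably in graded dimension two [Br2]. The *plus closure* $I^+\subseteq I^*$ consists of the elements lying in $IR'$ for some finite extension $R'$ of $R$. The two closures agree for parameter ideals [Sm], and in graded dimension two over finite fields [Br3]. The counterexample to equality of Brenner and Monsky [BrM] uses a transcendental base field.

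To my knowledge, the computability of $\operatorname{cd}(R,I)$ and of $I^*$, and the equality $I^*=I^+$ over finite fields, have all remained open.

### New results

Fix a prime field $k_0$ of characteristic $p\geq0$, with algebraic closure $k$.

**Theorem A.** *There is an algorithm which, given $P\in\mathbb Z[a_1,\dots,a_n]$ with $P(0)\ne0$, produces a smooth projective $k$-variety $Y$ and an $\mathbb A^1$-bundle $T\to Y$ such that*
$$\operatorname{cd}(T)=\dim Y\iff P\text{ has no zero in }\mathbb Z^n .$$
*The dimension of $Y$ depends only on $n$ and $\deg P$.*

By the Davis–Putnam–Robinson–Matiyasevich theorem [Ma], the polynomials without integer zeros do not form a recursively enumerable set. This holds even for a suitable fixed $n$ and degree. So $\operatorname{cd}(T)$ is not computable, even in a fixed dimension.

**Theorem B.** *The function $\operatorname{cd}(R,I)$ is not computable on finitely generated $k_0$-algebras. More precisely, each of the following is undecidable.*

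1. *Given $f\in k_0[x_1,\dots,x_n,y_1,\dots,y_m]$ of degree at most $3$, is $H^n_{(x_1,\dots,x_n)}(k_0[x,y]/(f))=0$?*
2. *Given a standard graded domain $R$ over a finite extension of $k_0$, with $\operatorname{Proj}R$ smooth, and a homogeneous prime $I$ of height one, is $H^{\dim R-1}_I(R)=0$?*
3. *For $k_0=\mathbb Q$: given a hypersurface ring $R$ as in (1) and an ideal $I$ with three generators, is $H^3_I(R)=0$?*

**Theorem C.** *Let $p>0$. Consider standard graded domains $R$ over finite fields of characteristic $p$, and homogeneous $R_+$-primary ideals.*

1. *It is undecidable whether a given form lies in $I^*$.*
2. *It is undecidable whether two given ideals $I\subseteq I'$ have the same Hilbert–Kunz multiplicity.*
3. *There exist such $R$ and $I$ with $I^*\ne I^+$.*

The dimensions involved are large. We do not settle whether affineness, the condition $\operatorname{cd}(T)=0$, is decidable.

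### Method

Cohomological dimension ignores nilpotents, so encodings that rely on them, such as the one in [BHK], do not apply. We use positivity of divisors instead.

Section 3 turns $P$ into a planar convex set, a projection of a slice of a pseudoeffective cone. This set contains the arc $\{(\tau^2,(1-\tau)^2):0<\tau\le 1\}$ exactly when $P$ has no zero. The same arc governs the Néron–Tate height at the nodes of an elliptic surface. Section 4 shows that this height is sensitive to the loss of any piece of the arc. Section 5 joins the two varieties, and Section 6 passes to rings.

Several ingredients are borrowed. The link between torsors, cohomological dimension and tight closure is due to Hochster [Ho] and Brenner [Br1]. Lemma 2.2 is close in spirit to [BS]. Projective bundles over varieties with non-polyhedral cones go back to Cutkosky [Cu], and we use moment matrices as in [La]. The divisors of Lemma 4.2 are models of the b-divisor of Burgos Gil, Kramer and Kühn [BKK]. Hankel determinants are used as in Pólya's rationality criterion.

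**Conventions.** Varieties are integral. Divisors are Cartier, possibly with rational or real coefficients, and $\mathcal O(D)$ is a sheaf of rational functions. Pullbacks keep their names. An alteration is a generically finite surjection of projective varieties. We write "psef" for pseudoeffective.

## 2. Affine line bundles

Let $Y$ be a projective variety of dimension $d\geq1$, with a divisor $L$ and a finite open cover $(U_\nu)$. Let $g_\nu\in k(Y)$ be such that $g_\nu-g_{\nu'}$ is a section of $\mathcal O(L)$ on $U_\nu\cap U_{\nu'}$. The sheaves
$$\bigoplus_{j\ge0}\mathcal O(-jL)\,(t-g_\nu)^j\subset k(Y)[t]\qquad\text{on }U_\nu$$
glue to a sheaf of algebras $\mathcal T_L$. Its relative spectrum $T$ is an $\mathbb A^1$-bundle over $Y$. Let $\mathcal T_L^{\le b}$ be the part of degree at most $b$ in $t$. It is filtered with quotients $\mathcal O(-jL)$, $0\le j\le b$.

**Lemma 2.1.** *We have $\operatorname{cd}(T)\le d$, with equality if and only if $\mathcal T_L$ has a nonzero $\mathcal O_Y$-linear map to a line bundle. This condition is unchanged by pullback along an alteration.*

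*Proof.* The bound holds because $T\to Y$ is affine. For $A$ ample on $Y$, every quasi-coherent sheaf on $T$ is a quotient of a sum of sheaves $\mathcal O_T(-jA)$. So equality holds if and only if some $H^d(Y,\mathcal T_L(-jA))$ is nonzero. The dual of this space is $\operatorname{Hom}(\mathcal T_L,\omega_Y(jA))$.

The sheaf $\omega_Y$ is torsion-free, and any line bundle embeds in $\omega_Y(jA)$ for large $j$. Any torsion-free coherent sheaf embeds in a sum of line bundles. This proves the criterion. The last assertion follows by pullback and adjunction, since the direct image of a line bundle under an alteration is torsion-free. ∎

**Lemma 2.2.** *Let $A$ be ample on $Y$. Suppose that for every $\varepsilon>0$ there are an alteration $Y'\to Y$ and a relatively ample divisor $M\le L$ on $Y'$ such that $M+\varepsilon A$ is nef and the $g_\nu-g_{\nu'}$ are sections of $\mathcal O(M)$ over $U_\nu\cap U_{\nu'}$. Then $\operatorname{cd}(T)=d$.*

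*Proof.* The hypothesis does not depend on $A$. Take a finite map $Y\to\mathbb P^d$, and let $A$ be the pullback of $\{x_0=0\}$. Consider the Čech class $\zeta=[1/(x_0\cdots x_d)]\in H^d(\mathbb P^d,\mathcal O(-d-1))$.

If $\operatorname{cd}(T)<d$, then $\zeta$ vanishes in $H^d(Y,\mathcal T_L^{\le b}(-d-1))$ for some $b$. Choose an integer $q_0>b$, a power of $p$ if $p>0$. Take $Y'$ and $M$ for some $\varepsilon<1/q_0$. Since $M+\varepsilon A$ is nef and $M+CA$ is ample for large $C$, the divisor $jM+A$ is ample for $1\le j\le q_0$. Since $M\le L$,
$$\zeta=0\quad\text{in }H^d\big(Y',\mathcal T_M^{\le b}(-d-1)\big).\tag{1}$$

Suppose $p=0$, and pull back to a resolution $Y''$ of $Y'$. Kawamata–Viehweg vanishing gives $H^{d-1}(Y'',\mathcal O(-jM-(d+1)A))=0$ for $1\le j\le b$. By (1), $\zeta$ then vanishes in $H^d(Y'',\mathcal O(-d-1))$. This is impossible, because the pullback $H^d(\omega_{\mathbb P^d})\to H^d(\omega_{Y''})$ is multiplication by the degree.

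Suppose $p>0$. Let $q=q_0q_1$, with $q_1$ a large power of $p$. Serre vanishing gives $H^1(Y',\mathcal O(qM+q_1A))=0$. So there is $\theta\in k(Y')$ such that $\theta-g_\nu^q$ is a section of $\mathcal O(qM+q_1A)$ over each $U_\nu$. The additive map $\sum c_jt^j\mapsto\sum c_j^q\theta^j$ sends $\mathcal T_M^{\le b}$ into $\mathcal O(bq_1A)$. Applying it to (1) shows that the class $[x_0^{bq_1}/(x_0\cdots x_d)^q]$ vanishes on $Y'$.

Let $h:Y'\to\mathbb P^d$ be the composite map. The map $\mathcal O\to h_*\mathcal O_{Y'}$ splits generically, and the sheaves $R^ih_*\mathcal O_{Y'}$ are torsion for $i>0$. By the Leray spectral sequence, a single nonzero form $c$ kills the kernel of
$$\bigoplus_j H^d(\mathbb P^d,\mathcal O(j))\to\bigoplus_jH^d(Y',\mathcal O(j)).$$
Hence $cx_0^{bq_1}\in(x_0^q,\dots,x_d^q)$. For large $q_1$ the left side has degree less than $q$, a contradiction. ∎

## 3. From a polynomial to a convex set of divisors

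For $\alpha,\beta\ge0$ put $\gamma(\alpha,\beta)=\alpha\beta/(\alpha+\beta)$, with $\gamma(0,0)=0$. For $(\alpha,\beta)\neq(0,0)$,
$$\alpha\tau^2+\beta(1-\tau)^2=\gamma(\alpha,\beta)+(\alpha+\beta)\Big(\tau-\frac{\beta}{\alpha+\beta}\Big)^2.\tag{2}$$
So $\gamma$ is a minimum of linear functions. In particular it is homogeneous and superadditive.

**Proposition 3.1.** *From $P$ one can compute:*

- *a smooth projective variety $X$ with a point $o$;*
- *effective divisors $N_0,\dots,N_r$ missing $o$, with $N_1,\dots,N_r$ very ample;*
- *vectors $c_1,\dots,c_r\in\mathbb Z_{>0}^2$ and an integer $\rho>0$.*

*These have the following properties. Put $N(\lambda)=N_0+\sum\lambda_iN_i$ and $c(\lambda)=(1,0)+\sum\lambda_ic_i$. Call $\lambda\in[-\rho,\infty)^r$ admissible if $N(\lambda)$ is psef.*

1. *For all admissible $\lambda$ and all $\alpha,\beta\geq0$, we have $c(\lambda)\cdot(\alpha,\beta)\ge\gamma(\alpha,\beta)$.*
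2. *If $P$ has an integer zero, there are integers $\alpha_0,\beta_0>0$ with $c(\lambda)\cdot(\alpha_0,\beta_0)\ge\gamma(\alpha_0,\beta_0)+1$ for all admissible $\lambda$.*
3. *Suppose $P$ has no integer zero. For each rational $\tau\in(0,1]$ there is a rational admissible $\lambda^\tau$ with $\sum_i\lambda_i^\tau=0$ and $c(\lambda^\tau)=(\tau^2,(1-\tau)^2)$. Moreover $N(\lambda^\tau)\sim_{\mathbb Q}N^\tau$ for an effective $\mathbb Q$-divisor $N^\tau$ missing $o$. One can take $\lambda^1=0$ and $N^1=N_0$.*

### Two building blocks

*Semidefinite matrices.* Fix an elliptic curve $E$, ordinary if $p>0$. For $v\in\mathbb Z^j$, let $p_v:E^j\to E$ be the corresponding homomorphism. By the theorem of the cube, there is a homomorphism $Q\mapsto[Q]$ from symmetric integer matrices to $\operatorname{Pic}(E^j)$ with
$$[vv^{\mathsf T}]=p_v^*\mathcal O_E(2\cdot 0_E).$$
These classes are globally generated, and $[\mathrm{Id}]$ is ample. The class $[Q]$ has degree $2v^{\mathsf T}Qv$ along the curve $y\mapsto(v_1y,\dots,v_jy)$, whose translates cover $E^j$. Hence, for real $Q$, if $[Q]$ is psef then $Q$ is positive semidefinite. We mark any point of $E^j$.

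*The integers.* Let
$$\Pi=\{y\in\mathbb R^3:\ y_2-(2j+1)y_1+j(j+1)y_0\ge0\text{ for all }j\in\mathbb Z\}.$$
Let $S\to\mathbb P^1$ be the blowup of the nine base points of a general pencil of plane cubics. Reducible and cuspidal cubics have codimension two, so all fibres are integral and the singular ones are nodal. We mark a node of a fibre. It lies on no section.

Let $\Phi=-K_S$ be the fibre class, and let $C_0,C_1$ be two exceptional curves. Define
$$[y]=y_0C_0+y_1(C_1-C_0-\Phi)+y_2\Phi,\qquad C_j=[(1,j,j^2)].$$
Then $C_i\cdot C_j=(i-j)^2-1$ and $C_j\cdot\Phi=1$. By Riemann–Roch, $C_j$ is effective, so it is a section plus a sum of fibres. Sections have self-intersection $-1$, so $C_j$ is the class of a section. In particular it misses the marked point.

The divisor $C_j+C_{j+1}+\Phi$ has degrees $0,0,2$ on its components, so it is nef. Its degree on $[y]$ is $2(y_2-(2j+1)y_1+j(j+1)y_0)$. Hence if $[y]$ is psef, then $y\in\Pi$.

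### Rounding by convex conditions

Take variables $s,a_0,a_1,\dots,a_n$, and define
$$u_0=s,\qquad u_{i+1}=a_0(u_i-a_i),\qquad w_i^\pm=1\pm2(a_i-u_i).$$
For integer $a_i$, the inequalities $w_i^\pm\ge0$ say that $a_i$ is a nearest integer to $u_i$.

Put $m=\max(2\deg P,\,n+3)$. Consider the following conditions on a linear functional $\ell$ on the real polynomials of degree at most $2m$.

- (C1) $\ell(h^2)\ge0$ for $\deg h\le m$.
- (C2) $\ell((s^2-1)h^2)\ge0$ for $\deg h\le m-1$.
- (C3) $(\ell(w),\ell(wa_i),\ell(wa_i^2))\in\Pi$ for $0\le i\le n$ and $w=w_i^\pm$. Equivalently, $\ell(w(a_i-j)(a_i-j-1))\ge0$ for all $j\in\mathbb Z$.
- (C4) $\ell(P^2-1)\ge0$.

**Lemma 3.2.** *If $P$ has an integer zero, there is a rational $s^\circ>1$ such that $\ell((s-s^\circ)^2s^{2m-2})>0$ for every $\ell$ satisfying (C1)–(C4) and $\ell(s^{2m})=1$.*

*Proof.* Let $(a_1^\circ,\dots,a_n^\circ)$ be a zero. Put $a_0^\circ=b=2\max_{i\geq1}|a_i^\circ|+2$ and $s^\circ=\sum_{j=0}^na_j^\circ b^{-j}$. At this point $u_i$ has the value $u_i^\circ=\sum_{j\ge i}a_j^\circ b^{i-j}$, so $|a_i^\circ-u_i^\circ|<1/2$.

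Suppose $\ell((s-s^\circ)^2s^{2m-2})=0$. By (C1) and (C2), the numbers $\ell((s-s^\circ)^2s^{2j})$, $0\le j\le m-1$, are nonnegative and nondecreasing. So they all vanish. Cauchy–Schwarz gives $\ell((s-s^\circ)s^j)=0$ for $j<2m$. Thus $\ell(1)=(s^\circ)^{-2m}>0$.

Call a variable $v$ *pinned* if $\ell((v-v^\circ)^2)=0$. By Cauchy–Schwarz, replacing a pinned variable $v$ by $v^\circ$ in a polynomial of degree at most $m$ does not change its value under $\ell$. We have shown that $s$ is pinned.

Suppose $s,a_0,\dots,a_{i-1}$ are pinned. These include all the variables of $u_i$. Put $y=a_i-a_i^\circ$ and $\theta=2(a_i^\circ-u_i^\circ)$, so $|\theta|<1$. In (C3) we may replace $w_i^\pm$ by $w^\pm=1\pm(\theta+2y)$. Thus $\ell$ is nonnegative on the four polynomials $w^\pm y(y-1)$ and $w^\pm y(y+1)$.

Since $w^++w^-=2$, we get $|\ell(y)|\le\ell(y^2)$. Also
$$w^+y(y-1)+w^-y(y+1)=-2y^2-2\theta y.$$
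Hence $\ell(y^2)\le|\theta|\,|\ell(y)|\le|\theta|\,\ell(y^2)$, and $a_i$ is pinned.

By induction all variables are pinned. So $\ell(P^2-1)=-\ell(1)<0$, contradicting (C4). ∎

### Proof of Proposition 3.1

Each of (C1), (C2), (C4) says that a symmetric matrix is positive semidefinite; we use monomial bases. Each condition in (C3) says that a vector lies in $\Pi$. These matrices and vectors are linear in $\ell$.

Let $X$ be the product of one block for each condition and one extra copy of $E$. Let $o$ be the product of the marked points. Let $A_X$ be a sum of ample classes from all the factors, equal to $[\mathrm{Id}]$ on each power of $E$.

For real $\delta$, let $\mathcal N(\ell,\delta)$ be $\delta A_X$ plus the classes of the matrices and vectors attached to $\ell$. If $\mathcal N(\ell,\delta)$ is psef, so is its component on each factor. In that case:

- $\delta\ge0$, by the extra factor;
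- $\ell(h^2)\ge-\delta\|h\|^2$ for $\deg h\le m$, where $\|h\|^2$ is the sum of the squares of the coefficients;
- if $\delta=0$, then (C1)–(C4) hold.

Put
$$\mathbf c(\ell,\delta)=\big(\ell(s^{2m-2})+3\delta,\ \ \ell((s-1)^2s^{2m-2})+3\delta\big).$$

For rational $\tau\in(0,1]$, set $s=1/\tau$ and successively choose $a_i$ to be a nearest integer to $u_i$. Then $1\le a_0\le2s$ and $|a_i|\le a_0$. Let $\ell_\tau$ be $\tau^{2m}$ times evaluation at this point. Then $\ell_\tau(s^{2m})=1$ and $\mathbf c(\ell_\tau,0)=(\tau^2,(1-\tau)^2)$. The values of $\ell_\tau$ on monomials are at most $\rho:=4^m$ in absolute value.

If $P(a_1,\dots,a_n)\neq0$, the matrices and vectors of $\ell_\tau$ are nonnegative rational multiples of ones of the form $vv^{\mathsf T}$ and $(1,j,j^2)$. So $\mathcal N(\ell_\tau,0)$ is represented by an effective $\mathbb Q$-divisor $N^\tau$ missing $o$. For $\tau=1$ we have $a_1=\dots=a_n=0$, and the multiples are integers. Since $P(0)\ne0$, this defines a divisor $N_0=N^1$ in all cases.

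Let $\ell^{(1)},\dots,\ell^{(r)}$ list the functionals $\pm$(coefficient of $\mu$), where $\mu$ runs over the monomials of degree at most $2m$ other than $s^{2m}$. Choose an integer $\delta_0\ge1$ such that each $\mathcal N(\ell^{(i)},\delta_0)$ is very ample. Let $N_i$ be a member of this class missing $o$, and let $c_i=\mathbf c(\ell^{(i)},\delta_0)\in\mathbb Z^2_{>0}$. Then $N(\lambda)$ has class $\mathcal N(\ell,\delta)$ and $c(\lambda)=\mathbf c(\ell,\delta)$, where
$$(\ell,\delta)=(\ell_1,0)+\sum_i\lambda_i(\ell^{(i)},\delta_0).$$
Note that $\ell(s^{2m})=1$.

For (3), give the two functionals belonging to $\mu$ the coefficients $\pm\frac12(\ell_\tau-\ell_1)(\mu)$. This yields $(\ell,\delta)=(\ell_\tau,0)$.

For (1), let $(\alpha,\beta)\neq(0,0)$ and $h=s^{m-1}(\beta s-\alpha-\beta)$. Then $\|h\|^2\le2(\alpha+\beta)^2$. Expanding $h^2$ gives, for admissible $\lambda$,
$$c(\lambda)\cdot(\alpha,\beta)-\gamma(\alpha,\beta)=\frac{\ell(h^2)}{\alpha+\beta}+3\delta(\alpha+\beta)\ \ge\ \delta(\alpha+\beta)\ \geq\ 0.$$

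For (2), choose positive integers $\alpha,\beta$ with $(\alpha+\beta)/\beta=s^\circ$. The left side above is positive if $\delta>0$. It is also positive if $\delta=0$, by Lemma 3.2. The admissible set is closed and the $c_i$ have positive entries, so the left side attains a positive minimum on it. A large multiple of $(\alpha,\beta)$ now satisfies (2). ∎

## 4. An elliptic surface

The surface and cohomology class constructed here do not depend on $P$.

Choose a map $E\to\mathbb P^1$ unramified over the singular values of $S\to\mathbb P^1$. Let $B\to E$ be the cover of smooth curves obtained by adjoining a square root of a function with simple zeros at all points above these values. Let $\pi:W\to B$ be the minimal resolution of $S\times_{\mathbb P^1}B$, with zero section $Z$ induced by $C_0$. It has $\sigma>0$ singular fibres, all of type $I_2$. Inseparable covers cause no difficulty, here or below.

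Let $F_1$ be the sum of the components of singular fibres that miss $Z$, and $F_2$ the sum of those that meet $Z$. The divisor $F=F_1+F_2$ is a sum of fibres, so it is nef. Choose a divisor $\mathfrak h$ on $B$ with $\mathcal O(\mathfrak h)\cong\mathcal O(-Z)|_Z$. Then $\deg\mathfrak h=\chi(\mathcal O_W)=\sigma/6$. Put
$$\Lambda=4Z+4\pi^*\mathfrak h-F_1 .$$
The bundle $\mathcal O(\Lambda)$ is trivial on $Z$, and has degree $2$ on each component of $F$.

Consider a base change with ramification index $e$ at a singular fibre. The nodes acquire local equation $uv=w^e$. The minimal resolution has a fibre $\Gamma_0+\dots+\Gamma_{2e-1}$ of type $I_{2e}$, with $\Gamma_0$ meeting the zero section. For $0\le i\le e$, the pullbacks of $(F_1,F_2)$ have multiplicities $(i,e-i)$ along $\Gamma_{\pm i}$, where indices are taken modulo $2e$.

**Lemma 4.1.** *Let $C\to W$ be a map from a smooth projective curve that dominates $B$. For $y\in C$ put $\alpha_y=\operatorname{ord}_yF_1$ and $\beta_y=\operatorname{ord}_yF_2$. Then $\Lambda\cdot C\ge\sum_y\gamma(\alpha_y,\beta_y)$.*

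*Proof.* The map defines a section of the minimal resolution of $W\times_BC$. By Shioda's formula [Sh, §8], its Néron–Tate height is
$$2(\pi^*\mathfrak h+Z)\cdot C-\sum_y\operatorname{contr}_y\ \ge0 ,$$
where a section meeting $\Gamma_{\pm i}$ in a fibre $I_{2e}$ contributes $i(2e-i)/2e$. Here $i=\alpha_y$ and $e=\alpha_y+\beta_y$, so the contribution is $\frac12\alpha_y+\frac12\gamma(\alpha_y,\beta_y)$. Multiply the inequality by $2$. ∎

For $e\ge1$, adjoin to $k(B)$ an $e$-th root of a function with simple zeros at the singular values of $\pi$. Let $W_e$ be the minimal resolution of the resulting base change of $W$. It has $\sigma$ singular fibres, of type $I_{2e}$. The only curves contracted by $W_e\to W$ lie over nodes of $F$.

For a prime divisor $\Gamma$ on $W_e$, let $(\alpha_\Gamma,\beta_\Gamma)$ be the multiplicities of $(F_1,F_2)$ along $\Gamma$. Define a $\mathbb Q$-divisor on $W_e$ by
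$$\Theta=\Lambda-\sum_\Gamma\gamma(\alpha_\Gamma,\beta_\Gamma)\,\Gamma .$$

**Lemma 4.2.** *The divisor $\Theta$ is nef. It has degree $2/e$ on each component of a singular fibre, and $\Theta^2=2\sigma/(3e)$. In particular, taking $e=1$, $\Lambda$ is nef.*

*Proof.* Summing over the singular fibres, we have
$$\Theta=4Z+4\pi^*\mathfrak h-\sum\sum_{i=0}^{2e-1}\frac{i(2e-i)}e\,\Gamma_i.$$
This gives $\Theta\cdot\Gamma_i=2/e$ and $\Theta\cdot Z=0$. Therefore
$$\Theta^2=16\cdot\frac{e\sigma}6-\frac{2\sigma}{e^2}\cdot\frac{e(4e^2-1)}3=\frac{2\sigma}{3e}.$$
For a horizontal curve $C$, superadditivity of $\gamma$ gives $\sum_\Gamma\gamma(\alpha_\Gamma,\beta_\Gamma)\,\Gamma\cdot C\le\sum_y\gamma(\alpha_y,\beta_y)$. So $\Theta\cdot C\ge0$ by Lemma 4.1. ∎

### A cohomology class

Since $B$ dominates $E$, there is a nonzero class in $H^1(B,\mathcal O_B)$ which, if $p>0$, is killed by no power of Frobenius. The divisor $K_W-\Lambda+F_1+Z$ has negative degree on a fibre, so $H^2(W,\mathcal O(\Lambda-F_1-Z))=0$. Also $\mathcal O(\Lambda-F_1)$ is trivial on $Z\cong B$. Hence our class is the restriction to $Z$ of some
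$$\eta\in H^1(W,\mathcal O(\Lambda-F_1)).$$
Put $K=k(W)$. Represent $\eta$ by a cocycle $(g_\nu-g_{\nu'})$ on a finite open cover $(U_\nu)$ of $W$, with $g_\nu\in K$.

**Proposition 4.3.** *Let $\alpha_0,\beta_0$ be positive integers and $e=\alpha_0+\beta_0$. On $W_e$ put*
$$\Xi=\Theta-\sum_{(\alpha_\Gamma,\beta_\Gamma)=(\alpha_0,\beta_0)}\Gamma .$$
*Let $\psi:K[t]\to K$ be $K$-linear. Suppose there is a divisor $A$ on $W_e$ such that*
$$\operatorname{div}\psi\big((t-g_\nu)^j\big)+j\Xi+A\ge0\quad\text{over }U_\nu\tag{3}$$
*for all $\nu$ and all $j\geq0$. Then $\psi=0$.*

Inequalities such as (3) are understood to hold for the zero function.

*Proof.* By Lemma 4.2, $\Theta\cdot\Xi=2\sigma/(3e)-4\sigma/e<0$. So $\Xi$ is not psef.

Consider the Hankel determinants $\Delta_l=\det(\psi(t^{i+j}))_{0\le i,j<l}$. Replacing $t$ by $t-g_\nu$ is a unipotent change of basis and does not change $\Delta_l$. So (3) gives
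$$\operatorname{div}\Delta_l+l(l-1)\Xi+lA\ge0\quad\text{on all of }W_e.$$
As $\Xi$ is not psef, $\Delta_l=0$ for all large $l$.

Kronecker's criterion says that a sequence in a field whose Hankel determinants eventually vanish is linearly recurrent. Thus $\psi$ kills a nonzero ideal of $K[t]$. Let $(Q)$ be the largest such ideal. Suppose $\psi\ne0$, so that $Q$ is nonconstant. The form $\psi(ff')$ on $K[t]/(Q)$ is nondegenerate, and remains so over $\overline K$.

Let $\Gamma$ be a prime divisor of $W_e$ whose generic point lies over $U_\nu$. Let $\xi$ be its coefficient in $\Xi$, and let $v$ be any extension of $\operatorname{ord}_\Gamma$ to $\overline K$. We claim that every root $\theta$ of $Q$ satisfies
$$v(\theta-g_\nu)\ge-\xi.\tag{4}$$
By nondegeneracy, some multiple $Q_1$ of $Q/(t-\theta)$ has $\psi(Q_1)\neq0$. Then
$$\psi\big((t-g_\nu)^jQ_1\big)=(\theta-g_\nu)^j\,\psi(Q_1).$$
Expand $Q_1$ in powers of $t-g_\nu$. By (3), the left side has valuation at least $-j\xi-O(1)$. Letting $j\to\infty$ proves (4).

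Suppose $Q$ has at least two distinct roots. Take the product of $\theta-\theta'$ over all ordered pairs of distinct roots. Some power of it lies in $K^\times$. By (4), this element shows that a positive multiple of $\Xi$ is linearly equivalent to an effective divisor, a contradiction.

So $Q$ has a single root $\theta$. Then $\theta^q\in K$, where $q=1$ if $p=0$, and $q$ is a power of $p$ otherwise. Since $\Xi\le\Lambda$, (4) shows that $\theta^q-g_\nu^q$ is a section of $\mathcal O_W(q\Lambda)$ on $U_\nu$. Thus $((g_\nu-g_{\nu'})^q)$ is a coboundary in $\mathcal O_W(q\Lambda)$. Restricting to $Z$ contradicts the choice of $\eta$. ∎

## 5. Proof of Theorem A

### The construction

Take the data of Proposition 3.1. For a vector $(c',c'')$, consider the divisor $c'F_1+c''F_2$ on $W$. Let $G_i$ and $G(\lambda)$ be the divisors attached in this way to $c_i$ and $c(\lambda)$. Thus $G(\lambda)=F_1+\sum\lambda_iG_i$. Form the projective bundle
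$$\mathcal P=\operatorname{Proj}_{X\times W}\operatorname{Sym}\Big(\mathcal O\oplus\bigoplus_{i=1}^r\mathcal O(N_i-G_i)\Big).$$
It has coordinate hyperplanes $H_0,\dots,H_r$ with empty intersection. It has rational fibre coordinates $z_1,\dots,z_r$ with
$$\operatorname{div}z_i=H_i-H_0+N_i-G_i .\tag{5}$$
The inclusions $\mathcal O(-G_i)\subset\mathcal O_W$ define a section $\iota:W\to\mathcal P$ over $\{o\}\times W$, along which every $z_i=1$. It misses $H_0$, and $\iota^*H_i=G_i$ for $i\geq1$.

Let $J_0\subset\mathcal O_{\mathcal P}$ be the ideal generated by the sections
$$fz_i-f(o)\in H^0(\mathcal P,\mathcal O(H_0+G_i)),\qquad f\in H^0(X,\mathcal O(N_i)),\quad1\le i\le r.\tag{6}$$
A common zero on $H_0$ would lie on every $H_i$, so $V(J_0)$ misses $H_0$. Over $W\setminus F$, the ideal $J_0$ is the ideal of $\iota(W)$. Indeed, $f=1$ gives $z_i-1$, and the $f$ with $f(o)=0$ cut out $o$ because $N_i$ is very ample.

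Choose an effective ample divisor $D$ on $W$ that misses the nodes of $F$, such that $D-G_i$, $D-G_i-F_1$ and $D-G_i-F_2$ are ample for all $i$. Let $Y$ be the blowup of $\mathcal P$ along $J=J_0+\mathcal O(-D)$. Write $J\mathcal O_Y=\mathcal O(-E_J)$. The divisor $D^\sharp=D-E_J$ is effective. Put
$$L_1=\Lambda-F_1+N_0+\rho\sum_{i=1}^rH_i,\qquad L=L_1+H_0+D^\sharp .$$
Since $L\ge\Lambda-F_1$, the pullback of $(U_\nu,g_\nu)$ from $W$ defines an $\mathbb A^1$-bundle $T=\operatorname{Spec}\mathcal T_L$ over $Y$.

### If $P$ has no zero, then $\operatorname{cd}(T)=\dim Y$

Fix an integer $l\ge1$, and let $\tau$ range over $\{1/l,2/l,\dots,1\}$. Put
$$G^\tau=\tau^2F_1+(1-\tau)^2F_2,\qquad\Sigma_\tau=N^\tau+\sum_{i=1}^r(\rho+\lambda_i^\tau)H_i .$$
Each $\Sigma_\tau$ is effective. By (5) and $\sum_i\lambda^\tau_i=0$,
$$L_1-\Sigma_\tau\sim_{\mathbb Q}\Lambda-G^\tau .$$

Adjoin roots of local equations and normalize. This gives a finite cover of $Y$ on which all the $\Sigma_\tau$ are Cartier with integer coefficients. Let $Y'$ be the blowup of this cover along $\sum_\tau\mathcal O(-\Sigma_\tau)$, and let $\mathcal O(-\Sigma)$ be the resulting invertible ideal.

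Put $M=L-\Sigma$. It is ample over $Y$, and
$$L\ge M\ge L-\Sigma_1\ge\Lambda-F_1.$$
We claim that $M+l^{-2}F$ is nef. Since $l$ is arbitrary, Lemma 2.2 then applies, with any ample $A$ on $Y$ such that $A-F$ is nef.

Let $C\to Y'$ be a nonconstant map from a smooth projective curve. The effective divisors $\Sigma_\tau-\Sigma$ have no common point. So for some $\tau$,
$$(L_1-\Sigma)\cdot C\ge(\Lambda-G^\tau)\cdot C.\tag{7}$$
On $Y$, the sections (6) define sections of $\mathcal O(H_0+G_i-E_J)$. Let $Y_0$ be their common zero set. It lies over $V(J_0)$, so it misses $H_0$. It also misses $D^\sharp$, because these sections and the equation of $D^\sharp$ generate the unit ideal.

*Case 1: $C$ does not map into $Y_0$.* Then $(H_0+G_i-E_J)\cdot C\ge0$ for some $i$. With (7), this gives
$$M\cdot C\ge(\Lambda+D-G_i-G^\tau)\cdot C\ge0.$$
The last inequality holds because $\Lambda$ is nef and $G^\tau$ is a convex combination of $0,F_1,F_2$.

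In the remaining cases $C$ maps into $Y_0$, so $M\cdot C=(L_1-\Sigma)\cdot C$.

*Case 2: $C$ maps to a point of $B$.* The divisor $\Lambda-G^\tau$ has degree $4$ on a smooth fibre. It has degrees $4\tau$ and $4(1-\tau)$ on the two components of a singular fibre. So $M\cdot C\ge0$ by (7).

*Case 3: $C$ dominates $B$.* Its image in $\mathcal P$ then lies in $\iota(W)$. We have
$$\iota^*L_1=\Lambda-F_1+\rho\sum G_i,\qquad\iota^*\Sigma_\tau=G^\tau-F_1+\rho\sum G_i.$$
At each $y\in C$ we have $\operatorname{ord}_y\Sigma=\min_\tau\operatorname{ord}_y\Sigma_\tau$. Using (2) and then Lemma 4.1,
$$\begin{aligned}M\cdot C&=\Lambda\cdot C-\sum_y\min_\tau\big(\alpha_y\tau^2+\beta_y(1-\tau)^2\big)\\&\ge\Lambda\cdot C-\sum_y\gamma(\alpha_y,\beta_y)-l^{-2}F\cdot C\ \ge\ -l^{-2}F\cdot C .\end{aligned}$$

As $F$ is nef, the claim holds in all three cases.

### If $P$ has a zero, then $\operatorname{cd}(T)<\dim Y$

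Take $\alpha_0,\beta_0$ from Proposition 3.1(2), and $W_e,\Xi$ from Proposition 4.3. Parts (1) and (2) of Proposition 3.1 give
$$\Lambda-G(\lambda)\le\Xi\quad\text{on }W_e,\text{ for every admissible }\lambda.\tag{8}$$

Suppose $\operatorname{cd}(T)=\dim Y$. The divisor $H_0+N_1+D$ is ample on $\mathcal P$, hence big on $Y$. By Lemma 2.1 there is a nonzero map $\phi:\mathcal T_L\to\mathcal O(A)$, where $A=\kappa(H_0+N_1+D)$ for some integer $\kappa>0$. At the generic point, $\phi$ is a $k(Y)$-linear map $k(Y)[t]\to k(Y)$. The function
$$\phi_{\nu j}=\phi\big((t-g_\nu)^j\big)$$
is a section of $\mathcal O(jL+A)$ over $U_\nu$.

Let $\mathbf y$ be the list consisting of local parameters of $X$ at $o$ and the functions $z_i-1$. These are local parameters on the generic fibre of $Y\to W$ at the $K$-point $\iota$. The divisors $L$ and $A$ miss this point. So every element of $\phi(K[t])$ has an expansion in $K[[\mathbf y]]$.

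Choose a monomial in $\mathbf y$, of degree $\kappa'$ say, that occurs in one of these expansions. Let $\psi(f)$ be its coefficient in $\phi(f)$. Then $\psi:K[t]\to K$ is $K$-linear and nonzero. We show that it satisfies (3).

*Away from $D$.* Let $U\subset U_\nu\setminus D$ be an affine open set. Over $U$ we have $Y=\mathcal P$. By (5), $\phi_{\nu j}$ is a sum of terms $fh\,z_1^{b_1}\cdots z_r^{b_r}$, where $b_i\ge-j\rho$ and
$$0\ne f\in H^0\Big(X,\mathcal O\big(jN_0+\sum b_iN_i+\kappa N_1\big)\Big),\qquad h\in H^0\Big(U,\mathcal O\big(j(\Lambda-F_1)-\sum b_iG_i\big)\Big).$$
Every Taylor coefficient of such a term is a constant multiple of $h$.

For $j\ge1$, the existence of $f$ shows that $\lambda=(b_1+\kappa,b_2,\dots,b_r)/j$ is admissible. The function $h$ is then a section of $\mathcal O(j(\Lambda-G(\lambda))+\kappa G_1)$. For $j=0$, the function $h$ is regular. By (8),
$$\operatorname{div}\psi\big((t-g_\nu)^j\big)+j\Xi+\kappa G_1\ge0\quad\text{over }U_\nu\setminus D.$$

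*Away from $F$.* Let $w\in U_\nu\setminus F$, and let $h$ now be a local equation of $D$ at $w$. Near $\iota(w)$ we have $J=(\mathbf y,h)$. The chart of $Y$ where $h$ generates $J$ is smooth over $W$ along the strict transform of $\iota(W)$, with relative coordinates $\mathbf y/h$.

Near the point of this strict transform above $w$, we have $L=\Lambda$ and $A=\kappa D$. Therefore
$$\phi_{\nu j}\in\mathcal O_W(j\Lambda+\kappa D)_w\,[[\mathbf y/h]].$$
Since $\Xi=\Lambda$ away from $F$, it follows that
$$\operatorname{div}\psi\big((t-g_\nu)^j\big)+j\Xi+(\kappa+\kappa')D\ge0\quad\text{over }U_\nu\setminus F.$$

The set $D\cap F$ is finite and contains no node, so no prime divisor of $W_e$ lies over it. Hence (3) holds with the divisor $\kappa G_1+(\kappa+\kappa')D$. Proposition 4.3 gives $\psi=0$, a contradiction.

### Effectivity and smoothness

The objects $E,S,W,\Lambda,(U_\nu,g_\nu)$ are finite data independent of $P$, and can be built into the algorithm. The remaining steps form products, linear systems, a projective bundle and a blowup. These are standard Gröbner basis computations over the computable field $k$. The choices of $\delta_0$, the $N_i$ and $D$ are found by search, since very ampleness can be tested.

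By de Jong's theorem [dJ], $Y$ has an alteration by a smooth projective variety. One is found by enumerating closed subschemes of the products $Y\times\mathbb P^j$. Pulling $T$ back to it does not affect the conclusion, by Lemma 2.1. Finally, $\dim Y=\dim X+2+r$ depends only on $n$ and $m$. This proves Theorem A. ∎

## 6. Proofs of Theorems B and C

Take $T=\operatorname{Spec}\mathcal T\to Y$ from Theorem A, and put $d=\dim Y$. We work over a finite extension $k'$ of $k_0$ over which all the data are defined. Field extension does not affect the vanishing of cohomology.

**Proof of B(2).** The variety $T$ is the complement of a section in the $\mathbb P^1$-bundle $\mathbb P(\mathcal T^{\le1})$. Let $R$ be a homogeneous coordinate ring of this bundle, and let $I$ be the ideal of the section. Then $\dim R=d+2$, and
$$H^{i+1}_I(R)=\bigoplus_jH^i(T,\mathcal O(j))\qquad(i\geq1).$$
So $\operatorname{cd}(R,I)\le d+1$, with equality if and only if $P$ has no zero. ∎

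From now on, $R$ is a homogeneous coordinate ring of $Y$, with a linear system of parameters $\mathbf x=x_0,\dots,x_d$. Choose a presentation
$$\mathcal O(-b)^{\oplus v}\to\mathcal O\oplus\mathcal O(-a)^{\oplus v'}\to\mathcal T^{\le1}\to0$$
in which $1\in\mathcal O$ maps to $1$. Take $b$ large enough that the entries of the presentation lie in $R$.

The algebra $\mathcal T$ is $\operatorname{Sym}\mathcal T^{\le1}$ with its two copies of $1$ identified. So $\mathcal T$ is the sheaf associated with a graded algebra
$$Q=R[y_1,\dots,y_{v'}]/(\mathsf My-\mathsf u),\qquad\deg y_i=a.$$
Here $\mathsf M$ is a matrix of forms of degree $b-a$, and $\mathsf u$ is a column of forms of degree $b$. Since $H^{d+1}_{(\mathbf x)}(Q)=\bigoplus_jH^d(Y,\mathcal T(j))$,
$$H^{d+1}_{(\mathbf x)}(Q)\neq0\iff P\text{ has no integer zero.}\tag{9}$$

For a sequence of $j$ elements, the $j$-th local cohomology is the last cokernel of the Čech complex. It is therefore right exact and commutes with base change. For a concatenation of two sequences, it is the composite of the two functors.

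**Proof of B(1).** Write $Q=\mathsf A/(h_1,\dots,h_l)$, where $\mathsf A$ is a polynomial ring over $k_0$ whose variables include $\mathbf x$. By introducing variables for products, we may assume $\deg h_i\le2$. Take new variables $\mathbf e=e_1,\dots,e_l$, and put
$$f=\sum e_ih_i,\qquad\mathcal M=H^l_{(\mathbf e)}(\mathsf A[\mathbf e]/(f)).$$

Grade $\mathcal M$ by degree in $\mathbf e$. Its pieces are finitely generated $\mathsf A$-modules, and the piece of degree $-l$ is $Q$. After inverting any $h_i$, the ideal $(\mathbf e)$ is generated by $l-1$ elements modulo $f$, so $\mathcal M$ becomes zero. Hence every piece has a finite filtration by quotients of $Q$. By right exactness,
$$H^{d+1+l}_{(\mathbf x,\mathbf e)}(\mathsf A[\mathbf e]/(f))=H^{d+1}_{(\mathbf x)}(\mathcal M)$$
vanishes if and only if $H^{d+1}_{(\mathbf x)}(Q)$ does. Now apply (9). ∎

**Proof of B(3).** This reduction is due to Huneke, Katz and Marley [HKM]. Let $I_2\subset\mathbb Q[x_1,\dots,x_6]$ be generated by the three maximal minors of the generic $2\times3$ matrix. By [Wa, Example 7.1],
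$$H^3_{I_2}(\mathbb Q[x_1,\dots,x_6])\cong H^6_{(x_1,\dots,x_6)}(\mathbb Q[x_1,\dots,x_6]).$$
By base change, in any $\mathbb Q$-algebra we may replace six members of a sequence by three minors without changing its top local cohomology.

In (1), adjoin variables to the ring and to the ideal until the number of generators is divisible by three. This does not affect vanishing. Then repeat the replacement until three generators remain. ∎

**Proof of Theorem C.** Consider the following condition, where $[q]$ means raising all entries to the $q$-th power:

$(*)$ Some $0\ne c\in R$ satisfies $c\,\mathsf u^{[q]}\in\operatorname{im}\mathsf M^{[q]}$ for all large powers $q$ of $p$.

Following Hochster [Ho], we show that $(*)$ holds if and only if $P$ has no zero.

Suppose $P$ has no zero. Lemma 2.1 gives a nonzero map $\mathcal T\to\mathcal O_Y(j)$ for some $j$. Taking sections of all twists and clearing a denominator, we get a nonzero $R$-linear map $\phi:Q\to R$. After precomposing with multiplication by an element of $Q$, we may assume $\phi(1)\neq0$. Applying $\phi$ to $\mathsf u^{[q]}=\mathsf M^{[q]}y^{[q]}$ gives $(*)$.

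Conversely, suppose that $(*)$ holds and that $P$ has a zero. By (9), there is an equation
$$(x_0\cdots x_d)^l=\sum_i x_i^{l+1}h_i$$
in $Q$, where the $h_i$ have degree at most some $\kappa$ in $y$. Write $c\,\mathsf u^{[q]}=\mathsf M^{[q]}y_q$, with $y_q$ a vector over $R$. There is a ring map $Q\to R[1/c]$ which is the $q$-th power on $R$ and sends $y$ to $y_q/c$. It yields
$$c^\kappa(x_0\cdots x_d)^{lq}\in\big(x_0^{(l+1)q},\dots,x_d^{(l+1)q}\big)R.$$
Apply a $k'[\mathbf x]$-linear map $\chi:R\to k'[\mathbf x]$ with $\chi(c^\kappa)\neq0$. We get $\chi(c^\kappa)\in(x_0^q,\dots,x_d^q)$ for all large $q$, which is impossible.

We now convert $(*)$ into a statement about ideals. Let $\mathbf e$ be a row of $v$ new variables. In the standard graded domain $R'=R[\mathbf e]$, put $f=\mathbf e\,\mathsf u$, and let $I_0$ be generated by the entries of $\mathbf e\,\mathsf M$. Clearly $(*)$ implies $f\in I_0^*$.

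Conversely, suppose $cf^q\in I_0^{[q]}$ for all large $q$, with $c\neq0$. Pick a monomial $\mathbf e^\beta$ whose coefficient $c_\beta\in R$ in $c$ is nonzero. For $q>\deg c$, comparing the coefficients of the monomials $\mathbf e^\beta e_i^q$ gives $(*)$ with multiplier $c_\beta$.

Finally, let $I=I_0+(R'_+)^{\deg f+1}$. This ideal is $R'_+$-primary. A multiplier $c$ for $f\in I^*$ can be taken homogeneous. For $q>\deg c$, the $q$-th powers of the added generators have degree greater than $\deg(cf^q)$. Therefore
$$f\in I^*\iff f\in I_0^*\iff P\text{ has no integer zero}.$$
This proves (1).

By [HH, Theorem 8.17], $f\in I^*$ if and only if $I$ and $I+(f)$ have the same Hilbert–Kunz multiplicity. This proves (2).

Membership in $I^+$ is recursively enumerable, since one can list the finite extensions and test ideal membership in each. If $I^*=I^+$ held for all the ideals just constructed, the polynomials without integer zeros would be recursively enumerable. They are not, which proves (3). ∎
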